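\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\ball{\mathbb{B}}
\newcommand\D{\mathscr{D}}
\newcommand\Gt{\widetilde G}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\dist{dist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand\themaintheorem{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{Smooth actions of groups of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Every manifold of dimension at least two carries a two-generated
  group of compactly supported $C^\infty$ diffeomorphisms whose word
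  growth is neither polynomial nor exponential.
\end{abstract}
\maketitle

\section{Introduction}

It follows from theorems of Milnor~\cite{milnor}, Wolf~\cite{wolf} and
Tits~\cite{tits} that a finitely generated linear group grows either
polynomially or exponentially. Grigorchuk~\cite{gri84} discovered that
this dichotomy fails for abstract groups. Diffeomorphism groups of
compact manifolds lie between these two classes, and a recurring
problem is to decide which theorems on linear groups survive for them;
see the survey~\cite{fisher}.
\smallskip

Given a group $\Gamma$ with a finite generating set, we write
$v_\Gamma(R)$ for the number of its elements of length at most $R$.
The growth of $\Gamma$ is \emph{subexponential} if
$v_\Gamma(R)^{1/R}\to1$, and is \emph{intermediate} if, in addition,
no polynomial bounds $v_\Gamma$.

On the interval, the fate of the dichotomy is known. Grigorchuk and
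Mach\`i~\cite{gm} showed that a torsion-free group $\Gt$ of
intermediate growth, introduced in~\cite{gri85}, acts faithfully by
homeomorphisms. Navas~\cite{navas} made such an action $C^1$. He also
proved that no further improvement is possible: for every $\alpha>0$,
a finitely generated group of $C^{1+\alpha}$ diffeomorphisms of
$[0,1]$ with subexponential growth is virtually nilpotent.

This leaves the question whether a group of smooth diffeomorphisms of
a compact manifold of higher dimension can have intermediate growth.
To our knowledge it has remained open, in every dimension. Compactness
matters, since each finitely generated group is a group of deck
transformations of some surface. The best known candidate is of no
use: the first Grigorchuk group contains elementary abelian $2$-groups
of all ranks, so by~\cite{mannsu} it acts faithfully on no closed
connected manifold.

\subsection{Main result}
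We answer the question in all dimensions from two on.

\begin{maintheorem}\label{thm:main}
  Let $M$ be a smooth manifold of dimension at least $2$, and let
  $O\subseteq M$ be open and non-empty. There exists a group $\Gamma$
  of intermediate growth, generated by two $C^\infty$ diffeomorphisms
  with compact support in $O$, that acts freely on a compact invariant
  set of positive measure.

  The generators may be chosen arbitrarily $C^\infty$-close to the
  identity and, if $M$ is given a volume form or a symplectic form, to
  preserve that form.
\end{maintheorem}

By Navas's theorem, the statement is false in dimension one. By Chou's
theorem~\cite{chou}, the groups $\Gamma$ are amenable but not
elementary amenable.

There is much freedom in the choice of $\Gamma$. To describe it we use
Agol's class of \emph{residually finite rationally solvable} (RFRS)
groups~\cite{agol}, recalled in Definition~\ref{def:rfrs}.

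\begin{maintheorem}\label{thm:imbed}
  Let $B_1,B_2,\dots$ be finitely generated RFRS groups of
  subexponential growth, and let $F\colon\N\to[1,\infty)$ satisfy
  $F(R)^{1/R}\to1$. The group $\Gamma$ of Theorem~\ref{thm:main} may
  be chosen to contain $\bigoplus_i B_i$, and to satisfy
  $v_\Gamma(R)\ge F(R)$ for infinitely many $R$.
\end{maintheorem}

Since countably many subexponential growth types always admit a common
subexponential upper bound, uncountably many growth types occur among
groups of area-preserving diffeomorphisms of the disc.

The passage from groups to diffeomorphisms is made by a general
statement. Let $\ball$ be the closed unit ball of $\R^p$, with
$p\ge2$. Denote by $\D$ the group of $C^\infty$ diffeomorphisms of
$\R^p$ that are the identity outside $\ball$ and preserve the standard
symplectic form (for $p$ even) or the standard volume form (for $p$
odd).

\begin{maintheorem}\label{thm:realise}
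  Let $\Gamma$ be a countable RFRS group, and let $\epsilon>0$. There
  is an imbedding $\Gamma\to\D$ under which $\Gamma$ acts freely on a
  compact invariant subset of $\ball$ of measure at least
  $(1-\epsilon)\vol\ball$. Any given finite subset of $\Gamma$ may be
  mapped into any given neighbourhood of the identity.
\end{maintheorem}

The closest earlier results we know concern right-angled Artin groups.
These were imbedded in groups of Hamiltonian diffeomorphisms by
Kapovich~\cite{kapovich}, and in the group of area-preserving
diffeomorphisms of the disc by Kim and Koberda~\cite{kimkoberda}.

Theorem~\ref{thm:realise} applies in particular to $\Gt$, see
Lemma~\ref{lem:base}. So the very group that cannot be smoothed on the
interval acts smoothly on the disc; this already settles the question
above, with four generators in place of two. Our construction relies
on cut-off functions, and says nothing about real-analytic actions.

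\section{Sketch of the proofs}

Our model for Theorem~\ref{thm:imbed} is the imbedding theorem of Bartholdi and
Erschler~\cite{be14}, which itself goes back to Neumann and
Neumann~\cite{nn}. For a group $P$ acting on the right on a set $Y$,
let $K\wr_Y P$ be the \emph{permutational wreath product}, the split
extension by $P$ of the group of finitely supported functions
$Y\to K$. If $f$ is supported at $y$ and $g\in P$, then $f^g=g^{-1}fg$
is supported at $yg$.

Bartholdi and Erschler store infinitely many group elements in a single
function on an orbit $X$ of the first Grigorchuk group $G$. The values
are written down one after the other, each so far from its predecessors
that it does not affect the ball on which the last growth estimate was
made. The resulting group is then a limit of subgroups of permutational
wreath products. These have subexponential growth, because inverted
orbits on $X$ are sublinear~\cite{be12}, and the estimates pass to the
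limit.

\subsection{Two limits}
We pass to a limit in two topologies.

(i) In the $C^\infty$ topology, a limit of nested twists gives Theorem~\ref{thm:realise}. A
homomorphism $\chi\colon H\to\Z$ lets $H$ act on $\ball$ by twists, in
which $h$ rotates most of $\ball$ by $\chi(h)/q$ of a full turn. The
subgroup $\chi^{-1}(q\Z)$ fixes pointwise a large family of small
balls, and any action of this subgroup may be inserted there. This
realises a permutational wreath product over $\Z/q$, and we iterate.
Rotations by a fixed angle on smaller and smaller balls would not
converge, even in $C^1$. However, $\chi$ takes its values in $\Z$ and
not in a finite group, so we are free to choose $q$ after all the
previous data. A huge $q$ makes the new twist invisible at any
prescribed precision. The RFRS condition says exactly that such steps
eventually detect every element.

Nested discs permuted by rotations are classical for a single
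map~\cite{bowenfranks}, and convergence through fast-growing
denominators is the method of Anosov and Katok~\cite{anosovkatok}.
Infinite products of diffeomorphisms with disjoint supports were used
to construct finitely generated groups by Calegari and
Freedman~\cite{cf}.

(ii) In the space of marked groups, the scheme of~\cite{be14} gives the groups of
Theorem~\ref{thm:imbed}. We cannot use those of~\cite{be14}: they
contain the derived subgroup of the coefficient group at every point
of an infinite orbit, and in general are not residually finite. We
replace $X$ by finite levels of the binary tree, and $G$ by $\Gt$.
The two generators of a group $K_i$ are placed at the two ends of the
Schreier graph of a very deep level. Short words then do not see that
these generators fail to commute, and the diagonal product $W$ of the
resulting wreath products has subexponential growth. Diagonal products
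of this kind appear in~\cite{kp,be17}. Forcing large growth on some
scales by approximation is an idea of Grigorchuk~\cite{gri84};
see~\cite{ez} for a recent account.

\section{Imbedding in the derived subgroup}

\begin{definition}\label{def:rfrs}
  A subgroup $H$ of a group $\Gamma$ is \emph{accessible} if there are
  subgroups $\Gamma=H_0\ge H_1\ge\dots\ge H_k=H$, homomorphisms
  $\chi_j\colon H_j\to\Z$ and integers $e_j\ge1$ such that
  \[H_{j+1}=\chi_j^{-1}(e_j\Z)\qquad\text{for all }j<k.\]
  The group $\Gamma$ is \emph{RFRS} if its accessible subgroups have
  trivial intersection. It is \emph{admissible} if it is RFRS,
  finitely generated, and of subexponential growth.
\end{definition}

For finitely generated groups this is a rewording of the definition
in~\cite{agol}, and it is the only form we use. For example, $\Z^r$ is
admissible.

\begin{lemma}\label{lem:closure}
  \begin{enumerate}
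  \item Accessible subgroups have finite index. Their preimages under
    homomorphisms, their accessible subgroups, their finite
    intersections and their normal cores are accessible.
  \item Subgroups and unrestricted direct products of RFRS groups are
    RFRS. So is every group that has an accessible RFRS subgroup.
  \item Let $K$ and $P$ be admissible, and let $P$ act on a finite set
    $Y$ with accessible kernel. Then $K\wr_YP$ is admissible.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Chains as in Definition~\ref{def:rfrs} may be pulled back and
  concatenated. In particular, conjugates of accessible subgroups are
  accessible, and if $H,H'$ are accessible then $H\cap H'$ is
  accessible in $H$. A normal core is a finite intersection of
  conjugates.

  (2) Pull accessible subgroups back along inclusions and coordinate
  projections. The last assertion is immediate from~(1).

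  (3) If $P_0$ is the kernel, then $K^Y\times P_0$ is the preimage of
  $P_0$ in $K\wr_YP$, so it is accessible. It is RFRS, and it has
  finite index and subexponential growth.
\end{proof}

The next proposition adapts the derived-subgroup and two-generator
arguments of~\cite{be14} to admissible groups. Finite cyclic groups
are replaced by $\Z$ acting through them.

\begin{proposition}\label{prop:derived}
  Every admissible group $B$ imbeds in the derived subgroup of a
  two-generated admissible group $K$.
\end{proposition}
\begin{proof}
  Write $B/[B,B]=\Z^r\oplus T$ with $T$ finite of order $e$. Let
  $\theta_1,\dots,\theta_r\colon B\to\Z$ be the coordinates on $\Z^r$,
  and let $c_1,\dots,c_r\in B$ lift its basis. The map
  \[b\mapsto\big(\underbrace{b,\dots,b}_{e},\,
    c_1^{-e\theta_1(b)},\dots,c_r^{-e\theta_r(b)}\big)\]
  is an injective homomorphism $B\to B^{e+r}$, and the entries of each
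  image have sum zero in $B/[B,B]$. The abelianisation of
  $H=B\wr_{\Z/(e+r)}\Z$ is $B/[B,B]\times\Z$, the first component being
  the sum of the entries. Thus $B$ imbeds in $[H,H]$.

  Let $h_1,\dots,h_m$ generate $H$, and put $L=2^{m+1}$. Define
  $x\colon\Z/L\to H$ by $x(2^j)=h_j$ for $1\le j\le m$ and $x=1$
  elsewhere. Let $K\le H\wr_{\Z/L}\Z$ be generated by $x$ and $\Z$. It
  is admissible, by Lemma~\ref{lem:closure}.

  Let $x_j\in K$ be the translate of $x$ by $-2^j$. Then $x_j(0)=h_j$,
  and $x_j$ is supported in $\{2^k-2^j:1\le k\le m\}$. For $j\ne j'$,
  the congruence $2^k-2^j\equiv2^{k'}-2^{j'}\pmod L$ is an equality of
  integers, and forces $k=j$ and $k'=j'$. So $[x_j,x_{j'}]$ has value
  $[h_j,h_{j'}]$ at $0$ and is trivial elsewhere. On functions
  supported at $0$, conjugation by $x_k$ acts as conjugation by $h_k$.
  Hence $[K,K]$ contains a copy of $[H,H]$.
\end{proof}

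\begin{lemma}\label{lem:freelike}
  For every $R$ there is a two-generated admissible group $K$ with
  $v_K(R)\ge3^R$.
\end{lemma}
\begin{proof}
  The free group $\Phi$ of rank two is residually a finite $2$-group.
  Choose a normal subgroup $H$ of $2$-power index that contains no
  non-trivial element of length $\le2R$, and put $K=\Phi/[H,H]$. The
  ball of radius $R$ of $\Phi$ injects into $K$.

  There is a chain from $\Phi$ to $H$ in which each step has index
  $2$, and each homomorphism from a free group to $\Z/2$ lifts to
  $\Z$. These lifts vanish on $[H,H]$, so the free abelian group
  $H/[H,H]$ is accessible in $K$. Lemma~\ref{lem:closure} applies.
\end{proof}

\section{Twists and wreath products}\label{sec:twists}

This section contains the proof of Theorem~\ref{thm:realise}. Here
diffeomorphisms act on the left. With the $C^\infty$ topology, $\D$ is
a topological group, and the metric
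\[\dist(\alpha,\beta)=\sum_{r\ge0}2^{-r}\min\big(1,\,
  \|\alpha-\beta\|_{C^r}+\|\alpha^{-1}-\beta^{-1}\|_{C^r}\big)\]
is complete. We give $\Hom(H,\D)$ the topology of pointwise
convergence, and write $\mathbf1$ for the trivial homomorphism.

Identify $\R^p$ with $\C^{p/2}$ or $\C^{(p-1)/2}\times\R$. For
$\theta\in\R$, let $r_\theta$ multiply all complex coordinates
$z_1,z_2,\dots$ by $e^{2\pi i\theta}$. Given $\delta\in(0,1)$, choose
a smooth function $\eta$ on $[0,\infty)$ that vanishes on $[1,\infty)$
and such that $\eta(|x|)=1$ on a concentric ball $\ball'$ with
$\vol\ball'>(1-\delta)\vol\ball$. Define the \emph{twists}
\[\tau_\theta(x)=r_{\theta\eta(|x|)}(x).\]
They rotate each sphere around the origin rigidly, so preserve volume.
For even $p$ they are the Hamiltonian flow of a radial function. Thus
$\theta\mapsto\tau_\theta$ is a continuous homomorphism $\R\to\D$, and
$\tau_\theta=r_\theta$ on $\ball'$.

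\subsection{Induction}
Fix $\delta$ and $\eta$ as above, a surjective homomorphism
$\chi\colon H\to\Z$, an element $u\in H$ with $\chi(u)=1$, and an
integer $q\ge1$. Put $H'=\chi^{-1}(q\Z)$.

Consider the part of the interior of $\ball'$ on which
$0<\arg z_1<2\pi/q$. Its images under $r_{j/q}$, for $0\le j<q$, are
disjoint and cover $\ball'$ up to a null set. By Vitali's covering
theorem, we may choose finitely many maps $\phi_l$, each a homothety
followed by a translation, that send $\ball$ into this sector and
satisfy the following: with $\phi_{j,l}=r_{j/q}\circ\phi_l$, the balls
$\phi_{j,l}(\ball)$ are pairwise disjoint and have total measure at
least $(1-\delta)\vol\ball$. For a compact set
$\Lambda\subseteq\ball$, define
\[I\Lambda=\bigcup_{j,l}\phi_{j,l}(\Lambda)\subseteq\ball,
  \qquad\text{so that}\qquad
  \vol(I\Lambda)\ge(1-\delta)\vol\Lambda.\]

For $g\in H$ and $0\le j<q$, write $gu^j=u^{j'}h_j$ with $0\le j'<q$
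and $h_j\in H'$. Given $\sigma\in\Hom(H',\D)$, set
\begin{equation}\label{eq:ind}
  (I\sigma)(g)=\tau_{\chi(g)/q}\circ
  \prod_{j,l}\phi_{j,l}\,\sigma(h_j)\,\phi_{j,l}^{-1}.
\end{equation}
The factors in the product are supported in disjoint balls. They
belong to $\D$, because $\phi_{j,l}$ multiplies the symplectic or
volume form by a constant.

\begin{lemma}\label{lem:ind}
  Formula~\eqref{eq:ind} defines a continuous map
  $I\colon\Hom(H',\D)\to\Hom(H,\D)$, with
  $(I\mathbf1)(g)=\tau_{\chi(g)/q}$.

  Let $L\le H'$ have finite index, let $\Lambda\subseteq\ball$ be
  compact, and let $\pi\colon\Lambda\to H'/L$ be locally constant.
  There is a locally constant map $I\pi\colon I\Lambda\to H/L$ with
  the following property. Whenever $\Lambda$ is invariant and $\pi$ is
  equivariant under $\sigma$, the same holds for $I\Lambda$ and $I\pi$
  under $I\sigma$.
\end{lemma}
\begin{proof}
  We have $j'\equiv j+\chi(g)\pmod q$, and the twists are rotations on
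  $\ball'$. Therefore
  \begin{equation}\label{eq:induced}
    (I\sigma)(g)\circ\phi_{j,l}=\phi_{j',l}\circ\sigma(h_j)
    \qquad\text{on }\ball.
  \end{equation}
  So $I\ball$ is invariant, and for each $l$
  equation~\eqref{eq:induced} describes the action of $H$ induced from
  the action $\sigma$ of $H'$ on $\ball$. Outside $I\ball$, the map
  $(I\sigma)(g)$ equals $\tau_{\chi(g)/q}$. It follows that $I\sigma$
  is a homomorphism. Continuity of $I$ and the value of $I\mathbf1$
  are read from~\eqref{eq:ind}.

  Define $(I\pi)(\phi_{j,l}(x))=u^j\pi(x)$ for $x\in\Lambda$.
  By~\eqref{eq:induced}, $g$ sends $\phi_{j,l}(x)$ to
  $\phi_{j',l}(\sigma(h_j)x)$. The value of $I\pi$ there is
  $u^{j'}h_j\pi(x)=gu^j\pi(x)$, as required.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem~\ref{thm:realise}]
  By Lemma~\ref{lem:closure}(1), each non-trivial element of $\Gamma$
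  lies outside some accessible normal subgroup. Intersect these
  subgroups successively, and concatenate the corresponding chains.
  We obtain $\Gamma=H_0\ge H_1\ge\cdots$, with
  $H_{k+1}=\chi_k^{-1}(e_k\Z)$ for homomorphisms
  $\chi_k\colon H_k\to\Z$, such that every $g\ne1$ has no conjugate in
  $H_k$ for $k$ large.

  Let $E_0\subseteq E_1\subseteq\cdots$ be finite sets exhausting
  $\Gamma$, with $E_0$ the given finite subset. Choose
  $\delta_k\in(0,1)$ with $\sum\delta_k<\epsilon$. We construct
  finite-index subgroups $L_k\le H_k$, starting from $L_0=\Gamma$, and
  continuous maps $I_k\colon\Hom(L_{k+1},\D)\to\Hom(L_k,\D)$. We then
  write
  \[\rho_k=I_0I_1\cdots I_{k-1}(\mathbf1)\in\Hom(\Gamma,\D),
    \qquad\rho_0=\mathbf1.\]

  Suppose $L_k$ and $I_0,\dots,I_{k-1}$ have been chosen. If $\chi_k$
  vanishes on $L_k$, take $L_{k+1}=L_k$, and let $I_k$ be the identity
  on homomorphisms, sets and maps. Otherwise the restriction of
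  $\chi_k$ to $L_k$ is an integer multiple of a surjective
  $\chi\colon L_k\to\Z$. Fix twists $\tau_\theta$ for
  $\delta=\delta_k$. For a multiple $q$ of $e_k$, put
  $L_{k+1}=\chi^{-1}(q\Z)\le H_{k+1}$, and let $I_k$ be given by
  Lemma~\ref{lem:ind}. Then
  \[\rho_{k+1}=I_0\cdots I_{k-1}\big(g\mapsto\tau_{\chi(g)/q}\big).\]
  The map $I_0\cdots I_{k-1}$ is continuous and does not depend on
  $q$. Hence $\rho_{k+1}\to\rho_k$ as $q\to\infty$, and we fix $q$ so
  large that
  \[\dist(\rho_{k+1}(g),\rho_k(g))<\delta_k\qquad\text{for all }g\in E_k.\]

  For every $g$ the sequence $\rho_k(g)$ is Cauchy. The limit $\rho$
  is a homomorphism $\Gamma\to\D$, and it maps $E_0$ within $\epsilon$
  of the identity. We may of course decrease $\epsilon$ at will.

  Put $\Lambda_k=I_0\cdots I_{k-1}\ball$. These compact sets decrease,
  and their intersection $\Lambda$ has measure at least
  $\prod(1-\delta_k)\vol\ball\ge(1-\epsilon)\vol\ball$. Apply
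  Lemma~\ref{lem:ind} repeatedly to the constant map
  $\ball\to L_k/L_k$. This yields a locally constant map
  $\pi_k\colon\Lambda_k\to\Gamma/L_k$ that is equivariant under
  $I_0\cdots I_{k-1}(\sigma)$ for \emph{every}
  $\sigma\in\Hom(L_k,\D)$, in particular under $\rho_m$ for all
  $m\ge k$. Its fibres are compact, so $\Lambda_k$ is invariant and
  $\pi_k$ is equivariant under $\rho$ as well.

  Consequently $\Lambda$ is invariant, and the stabiliser of any of
  its points lies in a conjugate of $L_k\le H_k$, for every $k$. That
  stabiliser is therefore trivial. In particular, $\rho$ is injective.
\end{proof}

\section{Grigorchuk's groups and their orbits}

From now on, groups act on the right. The first Grigorchuk group
$G=\langle a,b,c,d\rangle$ acts on finite and infinite words over
$\{0,1\}$. The generator $a$ changes the first letter, and
\begin{align*}
  (0w)b&=0(wa), & (0w)c&=0(wa), & (0w)d&=0w,\\
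  (1w)b&=1(wc), & (1w)c&=1(wd), & (1w)d&=1(wb).
\end{align*}
Put $Y_n=\{0,1\}^n$, $o=1^\infty$ and $X=oG$. We quote two results.
\begin{enumerate}
\item[(G1)] The group $G$ is transitive on each $Y_n$, and has
  intermediate growth~\cite{gri84}.
\item[(G2)] If $H$ is finitely generated of subexponential growth,
  then so is $H\wr_XG$; see~\cite{be12} and~\cite[\S5]{be14}.
\end{enumerate}

\subsection{The torsion-free group}
The group $\Gt=\langle\tilde a,\tilde b,\tilde c,\tilde d\rangle$ acts
on infinite sequences of integers. The generator $\tilde a$ adds $1$
to the first entry. The others obey the rules above, with `$0$' and
`$1$' standing for an even and an odd first entry, which is left
unchanged. Reduction modulo $2$ gives an epimorphism $\Gt\to G$,
through which $\Gt$ acts on $Y_n$ and on $X$. That $\Gt$ has
intermediate growth is due to Grigorchuk~\cite{gri85}; we include the
short deduction from (G1) and~(G2).

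\begin{lemma}\label{lem:base}
  The group $\Gt$ is admissible and has intermediate growth. The
  kernel $\Gt_n$ of its action on $Y_n$ is accessible, for all $n$.
\end{lemma}
\begin{proof}
  An element $g\in\Gt$ adds to the $(n+1)$st entry of a sequence an
  integer $\kappa(g,v)$ that depends only on the parities $v\in Y_n$ of
  the first $n$ entries. Indeed, this holds for the generators, and
  passes to products and inverses by the rule
  \[\kappa(gh,v)=\kappa(g,v)+\kappa(h,vg).\]
  We have $g=1$ if and only if all $\kappa(g,v)$ vanish.

  For $v\in Y_n$, the map $\kappa(\cdot,v)$ is a homomorphism
  $\Gt_n\to\Z$, and $\Gt_{n+1}$ is the intersection of the preimages
  of $2\Z$ under these maps. So all $\Gt_n$ are accessible. If
  $g\ne1$, pick $v\in Y_n$ with $\kappa(g,v)\ne0$. Either
  $g\notin\Gt_n$, or $g$ lies outside the accessible subgroup
  $\{h\in\Gt_n:\kappa(h,v)\in q\Z\}$ for $q$ large. Thus $\Gt$ is RFRS.

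  Let $\widehat G\le\Z\times(\Z^3\wr_XG)$ be generated by $(1,a)$ and
  the elements $(0,\lambda_ss)$ for $s\in\{b,c,d\}$. Here $\lambda_s$
  is supported at $o$, and its value is the basis vector $e_s$ of
  $\Z^3$. A word $w=s_1^{\pm1}\cdots s_k^{\pm1}$ has in $\widehat G$
  the function component
  \[\lambda(w)=\sum_{j:\,s_j\ne a}\pm\,e_{s_j}\,\delta_{o\,p_j^{-1}},\]
  where $p_j$ is the prefix preceding the $j$th letter, and $\delta_x$
  is the indicator function of $x$. We show that the image of $w$ in
  $\widehat G$ determines its image in $\Gt$.

  For $v$ empty, $\kappa(w,v)$ is the exponent sum of $a$. Let
  $v\in Y_n$ with $n\ge1$, and let $v^*$ be $v$ with its last letter
  changed. Then $\kappa(\tilde a,v)=0$. For $s\in\{b,c,d\}$, we have
  $\kappa(\tilde s^{\pm1},v)=0$ unless $v=1^{n-1}0$, and in that case
  $\kappa(\tilde s^{\pm1},v)=\pm\omega_n(e_s)$ for a linear form
  $\omega_n$ on $\Z^3$. Now $vp_j=1^{n-1}0$ if and only if
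  $v^*p_j=1^n$, that is, if and only if $op_j^{-1}$ begins with $v^*$.
  Therefore
  \[\kappa(w,v)=\sum_{x\in X\text{ beginning with }v^*}
    \omega_n\big(\lambda(w)(x)\big).\]
  So $\Gt$ is a quotient of $\widehat G$, and has subexponential growth
  by~(G2). It maps onto $G$, so its growth is not polynomial.
\end{proof}

\subsection{The two ends of a level}
The following points of $Y_{n+1}$ replace the spreading and locally
stabilising sequences of~\cite{be14}:
\[y_n=1^n1,\qquad y'_n=1^n0.\]

\begin{lemma}\label{lem:ends}
  Let $g\in\Gt$. For all large $n$ we have $y'_ng\ne y_n$, and
  \[y_ng=y_n\iff y'_ng=y'_n\iff og=o.\]
\end{lemma}
\begin{proof}
  Write the image of $g$ in $G$ as a product $s_1\cdots s_k$ of
  generators. Each generator changes at most one letter of a word.
  For $n\ge1$, it changes the $(n+1)$st letter only if the word begins
  with $1^{n-1}0$. The finitely many sequences $os_1\cdots s_j$ all end
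  in $1^\infty$, so for large $n$ none of them begins with $1^{n-1}0$.
  Hence $(1^nx)g=(1^ng)x$ for both $x\in\{0,1\}$. Finally, for large
  $n$ the equality $1^ng=1^n$ is equivalent to $og=o$.
\end{proof}

\section{The construction of $W$}

All groups in this section are marked by six generators, named
$\tilde a,\tilde b,\tilde c,\tilde d,f,f'$. The \emph{diagonal
product} of a family of marked groups is the subgroup of their
unrestricted direct product generated by the six diagonal elements.

For a group $K=\langle s,s'\rangle$ and $n\ge1$, put
\[W(K,n)=\langle\Gt,f,f'\rangle\le K\wr_{Y_{n+1}}\Gt,\]
where $f$ is supported at $y_n$ with value $s$, and $f'$ is supported
at $y_n'$ with value $s'$. If $K$ is admissible then so is $W(K,n)$,
by Lemmas~\ref{lem:closure} and~\ref{lem:base}.

Put also $W_\infty=\Z^2\wr_X\Gt$, marked by taking for $f,f'$ the two
basis vectors of $\Z^2$ placed at $o$. This group imbeds in
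$(\Z^2\wr_XG)\times\Gt$, so it has subexponential growth.

\begin{lemma}\label{lem:approx}
  For every $m$ there exists $n_0$ such that, for all $n\ge n_0$ and
  all $K$, each word of length at most $m$ that is trivial in
  $W_\infty$ is trivial in $W(K,n)$.
\end{lemma}
\begin{proof}
  Choose $n_0$ so that the conclusions of Lemma~\ref{lem:ends} hold
  for all $n\ge n_0$ and all $g$ of length at most $2m$. Rewrite the
  word as an element $h\in\Gt$ followed by a product of conjugates
  $(f^{\pm1})^g$ and $(f'^{\pm1})^g$, with $g\in\Gt$ of length at most
  $m$. Triviality in $W_\infty$ means that $h=1$ and that, for each
  $x\in X$, the exponents of the conjugates of $f$ with $og=x$ add up
  to zero, as do those of $f'$.

  In $W(K,n)$, the functions $f^g$ and $f'^g$ are supported at $y_ng$
  and $y_n'g$. For the conjugators at hand, a point $y_ng_1$ never
  equals a point $y_n'g_2$. Each of the equalities $y_ng_1=y_ng_2$ and
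  $y'_ng_1=y'_ng_2$ is equivalent to $og_1=og_2$. So at each point of
  $Y_{n+1}$ we multiply only powers of $s$, or only powers of $s'$,
  and the total exponent is zero.
\end{proof}

\begin{proposition}\label{prop:W}
  Let $B_1,B_2,\dots$ and $F$ be as in Theorem~\ref{thm:imbed}. There
  exists an admissible group $W$ that contains $\Gt$ and
  $\bigoplus_iB_i$, and such that for every $C\in\N$ the inequality
  $v_W(R)\ge F(CR)$ holds for infinitely many $R$.
\end{proposition}
\begin{proof}
  We choose inductively integers $n(i)$, elements $g_i\in\Gt$,
  two-generated admissible groups $K_i$ and radii $m(i)$. At step
  $i\ge1$ the choices are made in the following order.
  \begin{enumerate}
  \item Take $n(i)\ge1$ larger than all previous $n(j)$, and so large
    that for every $j<i$ both of the following hold. First,
    $y'_{n(i)}g_j\ne y_{n(i)}$. Second, all relations of $W_\infty$ of
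    length at most $2m(j)$ hold in $W(K,n(i))$, whatever $K$ is. This
    is possible by Lemmas~\ref{lem:ends} and~\ref{lem:approx}.
  \item Using (G1), take $g_i$ with $y'_{n(i)}g_i=y_{n(i)}$. Put
    $\ell_i=2|g_i|+1$, where $|g_i|$ is the word length.
  \item If $i=2j-1$, take $K_i$ with $B_j\le[K_i,K_i]$, by
    Proposition~\ref{prop:derived}. If $i$ is even, take $R_i\ge i$
    with
    \[3^{R_i}\ge\max\{F(R):R\le i\ell_iR_i\},\]
    which is possible because $F$ is subexponential. Then take $K_i$
    with $v_{K_i}(R_i)\ge3^{R_i}$, by Lemma~\ref{lem:freelike}.
  \item Let $W_i$ be the diagonal product of $W_\infty$ and the groups
    $W(K_j,n(j))$ for $j\le i$. It lies in a finite product of groups
    of subexponential growth, so we may take $m(i)\ge1$ with
    \[v_{W_i}(m(i))\le(1+1/i)^{m(i)}.\]
  \end{enumerate}
  Let $W$ be the diagonal product of all the $W(K_i,n(i))$. It contains
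  $\Gt$, and it is RFRS by Lemma~\ref{lem:closure}(2).

  \emph{Growth from above.} Consider two words of length at most
  $m(i)$ that are equal in $W_i$. They are equal in the factors of $W$
  with index $\le i$, by definition of $W_i$. They are equal in
  $W_\infty$, hence in all later factors, by~(1). Thus
  $v_W(m(i))\le v_{W_i}(m(i))$. Since $v_W$ is submultiplicative,
  \[\lim_{R\to\infty}v_W(R)^{1/R}=\inf_{R\ge1}v_W(R)^{1/R}\le1+1/i\]
  for all $i$. So $W$ has subexponential growth, and is admissible.

  \emph{Subgroups.} Consider $f$ and $f'^{g_i}$. In the $i$th factor
  both are supported at $y_{n(i)}$, and their values are the two
  generators $s,s'$ of $K_i$. In every other factor their supports are
  disjoint. For factors of index $j>i$, this was arranged in~(1). For
  $j<i$, note that $g_i$ fixes $1^{n(i)}$, hence also its prefix
  $y_{n(j)}$, and so does not send $y'_{n(j)}$ to $y_{n(j)}$.

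  It follows that $[f,f'^{g_i}]$ is trivial outside the $i$th factor,
  and equals there the function supported at $y_{n(i)}$ with value
  $[s,s']$. Its conjugates under $\langle f,f'^{g_i}\rangle$ generate
  a copy of $[K_i,K_i]$ inside the $i$th factor. Therefore $W$
  contains $\bigoplus_i[K_i,K_i]$, and with it $\bigoplus_jB_j$.

  \emph{Growth from below.} The elements $f$ and $f'^{g_i}$ have
  length at most $\ell_i$, and the group they generate maps onto $K_i$,
  generators to generators. For all even $i\ge C$ we obtain
  \[v_W(\ell_iR_i)\ge v_{K_i}(R_i)\ge3^{R_i}\ge F(C\ell_iR_i).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:imbed}]
  For Theorem~\ref{thm:main} alone, take all $B_i$ trivial and $F=1$.
  By Proposition~\ref{prop:derived}, the group $W$ of
  Proposition~\ref{prop:W} imbeds in a two-generated admissible group
  $\Gamma$. Since $\Gamma$ contains $\Gt$, its growth is intermediate.
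  If the generators of $W$ have length at most $C$ in $\Gamma$, then
  $v_\Gamma(CR)\ge v_W(R)\ge F(CR)$ for infinitely many $R$.

  Let $p=\dim M$, and choose an imbedding of a neighbourhood of
  $\ball$ onto an open subset of $O$. If $M$ has a symplectic form,
  Darboux's theorem lets us assume that its pull-back is a constant
  multiple of the standard one. The same can be done for a volume
  form, and all elements of $\D$ preserve the standard volume.
  Extension by the identity now gives a continuous injective
  homomorphism from $\D$ to the diffeomorphisms of $M$ that have
  compact support in $O$ and preserve the given form. We compose it
  with the imbedding $\Gamma\to\D$ of Theorem~\ref{thm:realise}.
\end{proof}

\begin{remark}
  The two generators of $K_i$ must be kept apart. If $f$ and $f'$ were
  both supported at $y_{n(i)}$, then $W$ would contain a free group,
  however fast the sequence $(n(i))$ grew.
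\end{remark}
\begin{proof}
  The subgroup $\langle f,f'\rangle$ would map onto every $K_i$. For
  even $i$, the group $K_i$ constructed in Lemma~\ref{lem:freelike}
  has no relation of length at most $2R_i$, and $R_i\to\infty$.
\end{proof}

\end{document}
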